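\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\widetilde Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Lk}{\operatorname{Lk}}

\title[A note on reduced free product $C^*$-algebras]
{A note on reduced free product $C^*$-algebras,\\ quotients and completely bounded approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a countable group $\Gamma$ with Cowling--Haagerup constant $1$ whose quotient by a central subgroup fails the approximation property of Haagerup and Kraus. We deduce that $C^*_r(\Gamma)$ has a faithful trace for which its reduced free product with $\C^2$ fails the completely bounded approximation property. Thus the completely contractive approximation property is not preserved by reduced free products, which settles the problem studied by Ricard and Xu. Nor is it preserved by quotients.
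\end{abstract}

\maketitle

Groups are countable and discrete, $C^*$-algebras have a unit, and a trace is a tracial state. We write $C^*_r(G)$ and $LG$ for the reduced $C^*$-algebra and the von Neumann algebra of a group $G$, and $\tau_G$ for their canonical trace.

The \emph{Schur norm} $\|k\|_S$ of a kernel $k$ on $X\times Y$ is the infimum of $\sup_x\|P(x)\|\sup_y\|Q(y)\|$ over all Hilbert space factorizations $k(x,y)=\langle P(x),Q(y)\rangle$. It is submultiplicative, lower semicontinuous for pointwise convergence, and determined by finite submatrices. The indicator of a relation $f(x)=g(y)$ has Schur norm at most $1$. Suppose that the kernels $k_j$ are supported in $X_j\times Y_j$, that each $x$ lies in at most $a$ of the $X_j$, and that each $y$ lies in at most $b$ of the $Y_j$. Taking the direct sum of factorizations gives
\begin{equation}\label{overlap}
\Big\|\sum_j k_j\Big\|_S\leqslant \sqrt{ab}\,\max_j\|k_j\|_S .
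\end{equation}

A $C^*$-algebra has the \emph{completely bounded approximation property} (CBAP) if its identity map is a point-norm limit of finite rank maps with uniformly bounded cb norms. It has the \emph{completely contractive approximation property} (CCAP) if the bound can be taken to be $1$. The weak$^*$ versions for von Neumann algebras use normal maps and point-ultraweak convergence.

For a function $\phi$ on a group $G$, let $\|\phi\|_S$ be the Schur norm of $\phi(g^{-1}h)$. The \emph{Cowling--Haagerup constant} $\Lambda(G)$ is the least $c\leqslant\infty$ such that $1$ is a pointwise limit of finitely supported functions with $\|\phi\|_S\leqslant c$. Let $Q(G)$ be the completion of $\ell^1(G)$ in the norm dual to $\|\cdot\|_S$. The group has the \emph{approximation property} (AP) if every element of $Q(G)$ which annihilates the finitely supported functions annihilates $1$. This holds if $\Lambda(G)<\infty$. Haagerup, and Haagerup and Kraus, related these notions as follows:

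\begin{thmA}[\cite{HK}; \cite{BO}, Sections 12.3 and 12.4]
$\Lambda(G)$ is the best bound both in the {\rm CBAP} of $C^*_r(G)$ and in the weak$^*$ {\rm CBAP} of $LG$. The group $G$ has {\rm AP} if and only if $C^*_r(G)$ has the operator space approximation property {\rm (OAP)}.
\end{thmA}

Exactness passes to reduced free products (\cite{Dyk}). Whether CCAP does so is the problem which motivated the work of Ricard and Xu, who proved:

\begin{thmB}[\cite{RX}]
Reduced free products of finite dimensional $C^*$-algebras have {\rm CCAP}, and free products of injective von Neumann algebras have weak$^*$ {\rm CCAP}. If $\Lambda(G_i)=1$ for all $i$, then $\Lambda(\ast_i G_i)=1$.
\end{thmB}

Further positive cases are due to Eckhardt (\cite{Eck}), who restates the problem, and to Hasegawa (\cite{Has}). Reckwerdt (\cite{Rec}) and Borst (\cite{Bor}) treated graph products. Each of these results requires something of the states.

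We show that the general answer is negative, even for faithful traces and with $\C^2$ as one of the factors (Proposition~\ref{main}). The other factor is $C^*_r(\Gamma)$, where $\Lambda(\Gamma)=1$ and $\Gamma$ is a central extension of a group $G$ without AP (Propositions~\ref{noAP} and~\ref{WA}).

One step of the proof resembles the method by which Boca (\cite{Bo2}) passes liftings and finite dimensional approximations to a full free product. Maps $\Phi_i$ on the factors are assembled by the formula
\begin{equation}\label{boca}
\Phi(a_1\cdots a_n)=\Phi_{i_1}(a_1)\cdots\Phi_{i_n}(a_n)
\end{equation}
on reduced words (\cite{Bo1}, \cite{Boz}). We apply an analogue of this formula in a quotient $G$ of a free product of free groups, where an element may have several reduced expressions. The product then depends on the expression, but only through a sign, so it defines a function on a central extension. With $\alpha_n=n^{-2/3}$, cutting off all the factors beyond the $n$-th costs at least a multiple of $\alpha_n^{-2}$ on $G$. On the extension it costs only a multiple of $\alpha_n^{-1}$, which is small enough to be removed by averaging over $n$.

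The group $G$ will act freely on a square complex which is not locally finite. We need two results on such complexes, due to Mizuta and to Wright respectively.

\begin{thmC}[\cite{Miz}, \cite{Wri}]
Let $d$ be the edge-path metric on the vertices of a {\rm CAT(0)} square complex.

{\rm (i)} The Schur norm of the indicator of $\{d(x,y)=j\}$ is bounded by a polynomial in $j$.

{\rm (ii)} The asymptotic dimension is at most $2$. That is, for each $\lambda$ there is a uniformly bounded cover of multiplicity at most $3$ such that every ball of radius $\lambda$ lies in one of its members.
\end{thmC}

We first describe the complex. Fix a large integer $n_0$ and put, for $n\geqslant n_0$,
\begin{equation*}
\alpha_n=n^{-2/3},\qquad L_n=2^{\lfloor n/2\rfloor^{50}},\qquad s_n=n^4L_n .
\end{equation*}
Note that $L_{n+1}=L_n^{1+o(1)}$, and that $L_{n+1}=L_n$ for even $n$. Take disjoint sets $X_n,Y_n$ with $L_n$ elements each, and let $V_n=X_n\cup Y_n$. The complex $Z$ has one \emph{white} vertex and, for each $n$, one \emph{black} vertex $c_n$, of \emph{level} $n$. The elements of $V_n$ are edges from the white vertex to $c_n$. For $n>n_0$ we shall choose
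\begin{equation*}
S_n\subset X_n\times Y_n\times X_{n-1}\times Y_{n-1}
\end{equation*}
and attach, for each $(a,b,a',b')\in S_n$, a square imposing the relation $ab^{-1}=a'b'^{-1}$. We call it an \emph{$n$-square} and give it a sign $\sigma=\pm1$.

This square contributes the edges $aa'$ and $bb'$ to the link of the white vertex. The link $\Lk_n$ of $c_n$ has vertex set $V_n$, one \emph{lower} edge for each $n$-square and one \emph{upper} edge for each $(n+1)$-square. All links are bipartite. In $\Lk_n$ we give a lower edge the weight $w=\sigma\alpha_n$ and an upper edge the weight $w=0$.

\begin{lemma}\label{random}
The squares and their signs can be chosen so that:

{\rm (i)} Every link has girth at least $8$.

{\rm (ii)} There is a summable sequence $(\varepsilon_n)$ such that, for every kernel $f$ on $X_n\times Y_n$, both numbers
\begin{equation*}
\frac1{s_n}\sum_{ab\ \mathrm{lower}}f(a,b),\qquad \frac1{s_{n+1}}\sum_{ab\ \mathrm{upper}}f(a,b)
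\end{equation*}
are within $\varepsilon_n\|f\|_S$ of the mean of $f$.

{\rm (iii)} For every large even $n$ there is a real symmetric kernel $\psi$ on $V_n$ with
\begin{align}
&\|\psi\|_S\leqslant2,\qquad |\psi(a,b)|\leqslant30\alpha_n\quad\text{for }a\neq b,\label{p1}\\
&\psi(a_0,a_j)=w(a_0a_1)\cdots w(a_{j-1}a_j),\label{p2}\\
&\sum_{b:\ ab\ \mathrm{lower}}|\psi(e,b)-w(ab)\psi(e,a)|^2\leqslant16\quad\text{for }e,a\in V_n,\label{p3}
\end{align}
where \eqref{p2} holds for all simple paths $a_0,\dots,a_j$ in $\Lk_n$ with $1\leqslant j\leqslant3$.
\end{lemma}

\begin{proof}
We choose squares at random and then discard a few. For odd $n$ let $K_n=1$ on $X_n\times Y_n$ and let all signs be $+1$.

For even $n$ write $\alpha=\alpha_n$, $L=L_n$ and $D=\lceil\log L/(100\alpha^2)\rceil$. Let $\Omega=\{\pm D^{-1/2}\}^D$, a set of unit vectors, with the uniform probability. A \emph{noisy step} from $p\in\Omega$ to $q\in\Omega$ consists in choosing a uniform sign $\varsigma$, and then independent coordinates $q_i$ with $\E(Dp_iq_i)=\varsigma\alpha$. Its density is
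\begin{equation*}
K^0(p,q)=\frac12\prod_i(1+\alpha Dp_iq_i)+\frac12\prod_i(1-\alpha Dp_iq_i).
\end{equation*}
On Walsh functions of degree $j$ this integral operator has eigenvalue $\alpha^j$ if $j$ is even and $0$ if $j$ is odd. Let $K=K^0$ where $|\langle p,q\rangle|\leqslant2\alpha$, and $K=0$ elsewhere. By Hoeffding's inequality, the mean of $D$ independent signs deviates by $t$ or more from its expectation with probability at most $2e^{-Dt^2/2}$. Hence the rows and columns of $K^0-K$ have integrals at most $2L^{-1/200}$. Using also $1+t\leqslant e^t$, we get
\begin{equation}\label{K}
0\leqslant K\leqslant e^2L^{1/50},\qquad \|K-1\|_{\rm op}\leqslant\alpha^2+2L^{-1/200}.
\end{equation}
Pick independent uniform vectors $p(a)\in\Omega$ for $a\in V_n$. Put $K_n(a,b)=K(p(a),p(b))$, and let the sign of a square $(a,b,a',b')$ be that of $\langle p(a),p(b)\rangle$, with $+1$ if this is zero.

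Given all the vectors, include each possible $n$-square independently with probability $s_nK_n(a,b)L_n^{-2}L_{n-1}^{-2}$. The sum $\Sigma_n$ of these probabilities satisfies $\E\Sigma_n\leqslant s_n$.

We check (ii) for this choice. Let $H$ be a real kernel on a product of two probability spaces, with rows $H_p$. The square of its operator norm is $\|\E_p(H_p\otimes H_p)\|$. Replacing the first measure by the empirical measure of $L$ independent points changes $\E_p(H_p\otimes H_p)$ by an operator of expected Hilbert--Schmidt norm at most $\|H\|_\infty^2L^{-1/2}$. Apply this to $K-1$ in each variable in turn. The norm $\eta_n$ of $K_n-1$, for the uniform probabilities on $X_n$ and $Y_n$, then satisfies
\begin{equation*}
\E\eta_n^2\leqslant\|K-1\|_{\rm op}^2+2e^4L^{2/50-1/2}.
\end{equation*}
Since $\eta_n=0$ for odd $n$ and $\sum\alpha_n^2<\infty$, we have $\sum\E\eta_n<\infty$.

For a real matrix $M$ let $\|M\|_\square$ be the maximum of $\sum M_{ab}\epsilon_a\epsilon'_b$ over all signs $\epsilon_a,\epsilon'_b$. Grothendieck's inequality gives $|\sum M_{ab}f(a,b)|\leqslant2\|M\|_\square\|f\|_S$. Let $M$ count the $n$-squares either according to $(a,b)$ or according to $(a',b')$, and let $\overline M$ be its expectation given the vectors. In both cases $\overline M/s_n$ is within $\eta_n$ of the uniform probability in the norm $\|\cdot\|_\square$. A centered variable $\zeta$ with $|\zeta|\leqslant1$ satisfies $\E e^{t\zeta}\leqslant\exp(t^2\E\zeta^2)$ for $0<t\leqslant1$. As there are at most $4^{L_n}$ choices of signs, taking $t=n^{-2}$ yields
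\begin{equation*}
\E\|M-\overline M\|_\square\leqslant t^{-1}L_n\log4+t\,\E\Sigma_n\leqslant3n^{-2}s_n .
\end{equation*}
So (ii) holds almost surely. It will still do so after we discard $O(n^{-3}s_n)$ of the $n$-squares in expectation, which we do in three rounds.

First discard all squares which take part in a link cycle of length at most $6$, double edges included. The edges of a link cycle come from distinct squares. Given the vectors, the expected number of edges between two link vertices with levels within $6$ of $n$ is at most $L_n^{-1+1/50+o(1)}$, by \eqref{K}. So the expected number of discarded $n$-squares is at most $L_n^{6/50+o(1)}$, and (i) holds.

Next let $n$ be even and $\beta=n^{-22}$. Given the vectors, the expected numbers of lower and upper edges between $a\in X_n$ and $b\in Y_n$ are at most $n^4K^0(p(a),p(b))/L$ and $(n+1)^4/L$. Consider the simple paths $a_0,\dots,a_j$ in $\Lk_n$, $j\leqslant3$, with a prescribed sequence of lower and upper edges. The expected number of those for which $(p(a_i))_i$ lies in a set $\mathcal E$ is at most
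\begin{equation}\label{paths}
2L(n+1)^{4j}\,\mathbb P'(\mathcal E).
\end{equation}
Here $\mathbb P'$ is the law of the chain which starts uniformly, takes a noisy step at a lower edge and an independent uniform step at an upper edge.

Given the signs $\varsigma$, the coordinates of this chain are independent. With probability at least $1-12e^{-D\beta^2/2}$, all its inner products are therefore within $\beta$ of their conditional means. In that case each $\varsigma$ equals the corresponding $\sigma$, because $\beta<\alpha$, and
\begin{equation}\label{accurate}
|\langle p(a_0),p(a_j)\rangle-w(a_0a_1)\cdots w(a_{j-1}a_j)|\leqslant\beta .
\end{equation}
In the second round, discard the squares of all paths violating \eqref{accurate}. Since $D\beta^2\geqslant n^6$ for large $n$, the loss is acceptable.

By \eqref{paths} with $j=2$, the sum of $\deg(a)(\deg(a)-1)$ over $\Lk_n$ now has expectation $O(n^8L)$. In the third round, discard the squares giving edges at vertices of $\Lk_n$ of degree greater than $n^7$. Their expected number is $O(nL)=O(n^{-3}s_n)$.

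It remains to prove (iii). Put $\psi_0(a,b)=\langle p(a),p(b)\rangle$. For $a\neq b$ the probability that $|\psi_0(a,b)|>30\alpha$ is at most $2L^{-4}$. So almost surely this happens for no pair once $n$ is large. Define $\psi$ by \eqref{p2} on pairs at distance $1$, $2$ or $3$ in $\Lk_n$, which is unambiguous by (i), and let $\psi=\psi_0$ elsewhere. The entries of $\psi-\psi_0$ are bounded by $\beta$ and each row has at most $3n^{21}$ nonzero entries. Thus $\|\psi-\psi_0\|_S\leqslant1$, and \eqref{p1} follows.

Finally, fix $a$ and put $r_b=p(b)-w(ab)p(a)$ for each lower edge $ab$. Then $\|r_b\|\leqslant2$, and $|\langle r_b,r_{b'}\rangle|\leqslant3\beta$ for $b\neq b'$ by \eqref{accurate}. The Gram matrix of these at most $n^7$ vectors has norm at most $5$, so $\sum_b|\langle p(e),r_b\rangle|^2\leqslant5$. Passing from $\psi_0$ to $\psi$ changes each $\langle p(e),r_b\rangle$ by at most $2\beta$, which gives \eqref{p3}.
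\end{proof}

Fix such a complex, and let $G$ be its fundamental group at the white vertex. By (i) and Gromov's link condition, the universal cover $\ZZ$ is a CAT(0) square complex. Its cells inherit colours, levels and signs. We identify the link of each vertex of level $n$ with $\Lk_n$, and the vertices of any link with the neighbours of its centre. Fix a white vertex $x_0$ of $\ZZ$.

We recall some standard geometry (\cite{Sag}, \cite{Che}). An edge path is a geodesic if and only if it crosses no hyperplane twice. Two geodesics with the same ends are related by \emph{flips}, each of which replaces two consecutive sides of a square by the other two. The set $I(x,y)$ of vertices on geodesics from $x$ to $y$ has at most $2^{d(x,y)}$ elements. Any three vertices $x,y,o$ have a median $m\in I(x,y)$, and $I(x,o)\cap I(y,o)=I(m,o)$. Suppose that a hyperplane is dual to edges at $v$ and at $v'$ and does not separate these vertices. Then it is dual to an edge at every vertex of any geodesic from $v$ to $v'$, and these edges are the rungs of a \emph{ladder} of squares.

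For $z\neq v$ let $\pi_v(z)$ be the set of neighbours of $v$ which are closer to $z$. It is either one vertex or the two ends of an edge in the link of $v$, and in the second case the corresponding square lies in $I(v,z)$. If $v\in I(x,y)\setminus\{x,y\}$, the neighbours of $v$ in $I(x,y)$ form the disjoint union of $\pi_v(x)$ and $\pi_v(y)$. By the girth condition, at most one edge of the link joins these two sets.

\begin{proposition}\label{noAP}
The group $G$ does not have {\rm AP}.
\end{proposition}

\begin{proof}
An $n$-square $s=(a,b,a',b')$ determines the element $g_s=ab^{-1}=a'b'^{-1}$ of $G$. Let
\begin{equation*}
\mu_n=\frac1{s_n}\sum_{s\in S_n}\delta_{g_s}\in\ell^1(G).
\end{equation*}
For fixed $e\in V_n$ we have $ab^{-1}=(ea^{-1})^{-1}(eb^{-1})$. So for any function $\phi$ on $G$, the kernel $\phi(ab^{-1})$ on $X_n\times Y_n$ has Schur norm at most $\|\phi\|_S$. Lemma~\ref{random}(ii) gives
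\begin{equation*}
|\mu_n(\phi)-\mu_{n+1}(\phi)|\leqslant2\varepsilon_n\|\phi\|_S,\qquad|\mu_n(1)-1|\leqslant\varepsilon_n .
\end{equation*}
Hence $\mu_n$ converges in $Q(G)$ to some $\mu$ with $\mu(1)=1$. If $g$ is in the support of $\mu_n$, the finite set $I(x_0,gx_0)$ contains a vertex of level $n$. Thus each $g$ lies in only finitely many supports, and $\mu$ annihilates the finitely supported functions.
\end{proof}

We turn to the analogue of \eqref{boca}. Fix a large even $n$, write $\alpha=\alpha_n$, and extend the kernel $\psi$ of Lemma~\ref{random} bilinearly to $\ell^1(V_n)$. Vertices of level $j>n$, and $j$-squares with $j>n$, will be called \emph{high}. For a function $\omega$ from the edges of $\ZZ$ to $\{\pm1\}$, let $\omega(\gamma)$ be its product along a path $\gamma$. We say that $\omega$ is \emph{adapted} if its product is $1$ around every $j$-square with $j<n$, and is $\sigma$ around every $n$-square. Fix an adapted $\omega$.

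For $v$ of level $n$, $z\neq v$ and $a\in\pi_v(z)$, define a vector of $\ell^1$-norm at most $2$ by
\begin{equation*}
\xi_v(z,a)=
\begin{cases}
\delta_a&\text{if }\pi_v(z)=\{a\},\\
(\delta_a+\sigma\delta_{a'})/(1+\alpha)&\text{if $\pi_v(z)$ is a lower edge $aa'$ of sign $\sigma$,}\\
0&\text{if $\pi_v(z)$ is an upper edge.}
\end{cases}
\end{equation*}
In the second case
\begin{equation}\label{white}
\xi_v(z,a')=\sigma\,\xi_v(z,a).
\end{equation}
Let $x,y$ be white and let $\gamma$ be a geodesic from $x$ to $y$. For a black vertex $v$ of $\gamma$, with predecessor $a$ and successor $b$, put
\begin{equation*}
f_v=
\begin{cases}
1&\text{if $v$ has level less than $n$,}\\
\alpha^{-1}\psi\big(\xi_v(x,a),\xi_v(y,b)\big)&\text{if $v$ has level $n$,}\\
0&\text{if $v$ is high.}
\end{cases}
\end{equation*}
The two vectors have disjoint supports, so $|f_v|\leqslant120$ by \eqref{p1}. Define
\begin{equation}\label{product}
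k(x,y)=\omega(\gamma)\prod_{v\in\gamma\ \mathrm{black}}f_v .
\end{equation}

\begin{lemma}\label{welldefined}
The number $k(x,y)$ does not depend on $\gamma$. It vanishes if $I(x,y)$ contains a high vertex.
\end{lemma}

\begin{proof}
Write $I=I(x,y)$. Suppose that $v\in I$ has level $n$, and that $a\in\pi_v(x)$ and $b\in\pi_v(y)$ are adjacent in its link. If neither vector is zero, expanding with \eqref{p2} gives
\begin{equation}\label{black}
\psi\big(\xi_v(x,a),\xi_v(y,b)\big)=w(ab).
\end{equation}
Together with \eqref{white}, this shows that $f_v=0$ whenever $v$ is a corner of a high square contained in $I$.

We may assume that \eqref{product} is nonzero for some $\gamma$. Then $\gamma$ has the following property: none of its black vertices is high or is a corner of a high square in $I$. We claim that flips preserve this property. Only a flip which replaces $a,v,b$ by $a,v',b$, with $v$ black, needs attention. Its square is not high, so $v'$ is not high. Suppose that $v'$ is a corner of a high square in $I$. As $ab$ is the only link edge from $\pi_{v'}(x)$ to $\pi_{v'}(y)$, that square is spanned by one of these sets, say $\pi_{v'}(x)$. Its other black corner $u$ is high and belongs to $\pi_a(x)$. The predecessor of $a$ on $\gamma$ is then either $u$ or spans a high square in $I$ with $a$ and $u$. This contradiction proves the claim, so $I$ has no high vertex.

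It remains to see that a flip across a $j$-square with $j\leqslant n$ preserves \eqref{product}. For $j<n$ nothing changes. For $j=n$ the flip multiplies $\omega(\gamma)$ by $\sigma$. It also multiplies $\prod f_v$ by $\sigma$, by \eqref{white} if it moves a white vertex and by \eqref{black} if it moves a black one.
\end{proof}

The next lemma is the main estimate. However many letters of level $n$ occur in \eqref{product}, the factor $\alpha^{-1}$ is paid only once.

\begin{lemma}\label{blocks}
Let $W$ be the set of white vertices within distance $R\geqslant1$ of a vertex $o$. Let $W_n$ consist of those $x\in W$ for which $I(x,o)$ contains a vertex of level $n-1$ or $n$, and let $W_n'=W\setminus W_n$. There is a constant $C_R$, depending only on $R$, such that the Schur norm of $k$ is at most
\begin{itemize}
\item[(i)] $1$ on $W_n'\times W_n'$,
\item[(ii)] $C_R$ on $W_n\times W_n'$ and on $W_n'\times W_n$,
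\item[(iii)] $C_R\alpha^{-1}$ on $W_n\times W_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We compute $k(x,y)$ along a geodesic $\gamma$ through the median $m$ of $x,y,o$. Its two halves $\gamma_x$ and $\gamma_y$ lie in $I(x,o)$ and $I(y,o)$.

(i) Let $U$ be the set of vertices $z$ such that $I(z,o)$ has no vertex of level $n$. Call a path or a square \emph{low} if all its black vertices have level less than $n$. A square in $U$ with one black corner of level less than $n$ is low. Hence, if $z\in U$ and $z'\in I(z,o)$ are joined by one low geodesic, then all geodesics joining them are low, and $\omega$ takes the same value on all of them.

Starting from a vertex $z\in U$ which is not high, move towards $o$ along a low geodesic for as long as possible. The endpoint $t(z)$ is independent of the choices, by induction on $d(z,o)$. Indeed, two possible first steps span a low square, and both can be continued to its fourth corner. Let $\epsilon(z)$ be the value of $\omega$ on such a path.

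Let $x,y\in W_n'$. If $\gamma$ is low, then $t(x)=t(m)=t(y)$ and $k(x,y)=\epsilon(x)\epsilon(y)$. Otherwise $k(x,y)=0$. If $t(x)=t(y)$, this vertex lies in $I(m,o)$, so $\gamma_x$ and $\gamma_y$ extend to geodesics ending there, and $\gamma$ is low. Therefore $k(x,y)=\epsilon(x)\epsilon(y)1_{t(x)=t(y)}$.

(ii) and (iii) For each $x\in W$ list $I(x,o)$ as $v_1(x)=x,\dots,v_M(x)=o$, with $M=2^R$ and repetitions allowed. The \emph{type} of $x$ records the mutual distances of these vertices, and whether each is white, high, of level $n$, of level $n-1$ or of smaller level. The \emph{pattern} of $(x,y)$ consists of the two types and the set $\{(i,j):v_i(x)=v_j(y)\}$. The number of patterns is bounded in terms of $R$, and the indicator of each has Schur norm at most $2^{M^2}$.

It is thus enough to work on the set $\mathcal P$ of pairs with one pattern. By the \emph{cost} of a function on $\mathcal P$ we mean the least Schur norm of an extension to $W\times W$. The cost is subadditive and submultiplicative.

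On $\mathcal P$ the median has fixed indices in both lists, and we may choose $\gamma_x$ and $\gamma_y$ with fixed indices too. So $\gamma_x$ is a function of $x$, $\gamma_y$ is a function of $y$, and $\omega(\gamma)$ has cost at most $1$. The pattern determines whether $I(x,m)\cup I(m,y)$ has a high vertex. By Lemma~\ref{welldefined} we may assume that it has none. We now estimate the factors $f_v$ with $v$ of level $n$.

If $v=m$, the two vectors in $f_v$ are functions of $x$ and of $y$ respectively. By \eqref{p1} the cost is at most $8/\alpha$. This case occurs only if $x,y\in W_n$.

Let $v\neq m$, and by symmetry let $v\in\gamma_x$, with predecessor $a$ and successor $b$. Write
\begin{equation*}
f_v=f_v^0+e_v,\qquad f_v^0=\alpha^{-1}\psi\big(\xi_v(x,a),\xi_v(m,b)\big).
\end{equation*}
The term $f_v^0$ is a function of $x$ bounded by $120$. We have $\pi_v(m)\subset\pi_v(y)$, so $e_v=0$ unless
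\begin{equation}\label{extra}
\pi_v(m)=\{b\},\qquad\pi_v(y)=\{b,b'\}.
\end{equation}
In that case the hyperplane $\hh$ dual to $vb'$ separates $m$ from $y$. Since $\gamma$ crosses $\hh$ after $m$, there is a ladder dual to $\hh$ along $\gamma$ from $v$ to $m$.

Call $\hh$ \emph{admissible} for $x$ if it arises in this way from some $y$ with $(x,y)\in\mathcal P$. The corresponding value of $e_v$ depends only on $x$ and $\hh$. Denote it by $\Delta(x,\hh)$, and put $\Delta(x,\hh)=0$ for all other $\hh$. If an admissible $\hh$ separates $m$ from $y$, then \eqref{extra} holds with its vertex $b'$. So on $\mathcal P$
\begin{equation*}
e_v(x,y)=\sum_{\hh\text{ separating $m$ from $y$}}\Delta(x,\hh).
\end{equation*}
The range of summation is a function of $y$ and has at most $R$ elements. Hence $e_v$ has cost at most $\sqrt R\,\sup_x\|\Delta(x,\cdot)\|_{\ell^2}$.

Suppose that $d(v,m)\geqslant2$, and let $c$ follow $b$ on $\gamma_x$. The rung at $b$ is a common neighbour of $v$ and $c$ in the link of $b$. By the girth condition there is at most one admissible $\hh$, so $e_v$ has cost at most $240\sqrt R$.

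Suppose that $d(v,m)=1$, so that $b=m$. The ladder is a square $v,m,u,b'$ with $u\in\pi_m(y)$. As $u$ is not high, it has level $n-1$. Thus $e_v$ can be nonzero only if $x,y\in W_n$. Moreover $bb'$ is a lower edge, of sign $\sigma$ say, and
\begin{equation*}
\Delta(x,\hh)=\frac{\sigma}{\alpha(1+\alpha)}\,\psi\big(\xi_v(x,a),\,\delta_{b'}-w(bb')\delta_b\big).
\end{equation*}
Distinct hyperplanes give distinct $b'$. By \eqref{p3} the cost of $e_v$ is at most $8\sqrt R/\alpha$.

Finally we multiply the factors, of which there are at most $R$. If $m$ is black, only $f_m$ can contribute $\alpha^{-1}$. If $m$ is white, only its neighbours $v\in\gamma_x$ and $v'\in\gamma_y$ can. Suppose that both have level $n$. Then $e_ve_{v'}=0$ on $\mathcal P$: otherwise the vertices $u\in\pi_m(y)$ and $u'\in\pi_m(x)$ of level $n-1$ found above would give a cycle $v,u,v',u'$ in the link of $m$. So
\begin{equation*}
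f_vf_{v'}=f_v^0f_{v'}^0+e_vf_{v'}^0+f_v^0e_{v'},
\end{equation*}
and again $\alpha^{-1}$ occurs only once. In every case it is absent unless $x,y\in W_n$.
\end{proof}

To pass from balls to the whole complex we use Theorem C(ii).

\begin{lemma}\label{local}
For all $r\geqslant1$ and $\varepsilon>0$ there is $R$ with the following property. Let $X$ be a set mapping to the vertices of $\ZZ$, with the induced pseudometric. Let $\kappa$ be a kernel on $X$ supported in $\{d\leqslant r\}$, with Schur norm at most $c$ on the preimage of every ball of radius $R$. Then $\|\kappa\|_S\leqslant(1+\varepsilon)c$.
\end{lemma}

\begin{proof}
We may assume that $X$ is finite. Fix $J>8$, take a cover as in Theorem C(ii) with $\lambda=(J+1)r$, and let $R$ bound the diameters of its members. For $0\leqslant j\leqslant J+1$ let $\mathcal U_j(x)$ be the set of members containing the ball of radius $jr$ about the image of $x$. These sets decrease with $j$ and have between one and three elements. So each $x$ lies in at most four of the sets
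\begin{equation*}
T_j=\{x:\mathcal U_{j-1}(x)\neq\mathcal U_{j+1}(x)\},\qquad1\leqslant j\leqslant J.
\end{equation*}
Let $\chi_j$ be the indicator of $\mathcal U_j(x)=\mathcal U_j(y)$. The kernel $\kappa\chi_j$ is block diagonal and has Schur norm at most $c$. If $d(x,y)\leqslant r$, then $\mathcal U_{j+1}(x)\subset\mathcal U_j(y)\subset\mathcal U_{j-1}(x)$, and symmetrically. So $\kappa(1-\chi_j)$ is supported in $T_j\times T_j$. Averaging over $j$ and using \eqref{overlap}, we obtain $\|\kappa\|_S\leqslant c+8\|\kappa\|_S/J$. Now take $J$ large.
\end{proof}

We can now define the central extension. Since $\ZZ$ is contractible, for each $j>n_0$ there is a sign function $\omega_j$ on its edges whose product is $\sigma$ around each $j$-square and $1$ around all other squares. A closed path bounds, modulo $2$, a finite set of squares. So the value of $\omega_j$ on a closed path is invariant under translation by $G$, and it is $1$ for all but finitely many $j$.

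Let $\F$ be the fundamental group of the $1$-skeleton of $Z$, and let $H$ be the kernel of the quotient map $g\mapsto\bar g$ onto $G$. Each $g\in\F$ lifts to a path $\tilde g$ from $x_0$ to $\bar gx_0$. The homomorphism
\begin{equation*}
\theta:H\rightarrow\bigoplus_j\{\pm1\},\qquad\theta(h)=\big(\omega_j(\tilde h)\big)_j ,
\end{equation*}
is invariant under conjugation by $\F$. Therefore $\Gamma=\F/\operatorname{Ker}\theta$ is a central extension of $G$ by an elementary abelian $2$-group.

\begin{proposition}\label{WA}
$\Lambda(\Gamma)=1$.
\end{proposition}

\begin{proof}
Given $g\in\F$, choose a geodesic $\gamma$ from $x_0$ to $\bar gx_0$. Write $g=h[\gamma]$, where $[\gamma]\in\F$ is its projection and $h\in H$.

Let $n$ be large and even, and let $J$ be a finite set of integers greater than $n$. Then $\omega=\omega_n\prod_{j\in J}\omega_j$ is adapted. With $k$ the associated kernel, put
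\begin{equation*}
\phi_{n,J}(g)=\omega(\tilde g)\,k(x_0,\bar gx_0)=\omega(\tilde h)\prod_{v\in\gamma}f_v .
\end{equation*}
This is a function on $\Gamma$. The factors $f_v$ and the values of $\omega$ on closed paths are $G$-invariant, so
\begin{equation}\label{invariant}
\phi_{n,J}(g_1^{-1}g_2)=\omega(\tilde g_1)\,\omega(\tilde g_2)\,k(\bar g_1x_0,\bar g_2x_0).
\end{equation}
Average over all $J\subset\{n+1,\dots,l\}$ and let $l\rightarrow\infty$. The pointwise limit is
\begin{equation*}
\phi_n(g)=
\begin{cases}
\theta(h)_n\prod_{v\in\gamma}f_v&\text{if $\theta(h)_j=1$ for all $j>n$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation*}
For fixed $g$ we have $\phi_n(g)=1$ for all large $n$.

Write $|g|=d(x_0,\bar gx_0)$. For each $r$, only finitely many $g\in\Gamma$ with $|g|\leqslant r$ have $\phi_n(g)\neq0$. Indeed, $[\gamma]$ must then be a word of length at most $r$ in the finitely many edges of level at most $n$, and $\theta(h)$ must lie in a finite group.

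Map $\Gamma$ to $\ZZ$ by $g\mapsto\bar gx_0$. The signs in \eqref{invariant} do not affect Schur norms, and the sets $W_n$ do not depend on $\omega$. So $\phi_n(g_1^{-1}g_2)$ satisfies the estimates of Lemma~\ref{blocks} on the preimages of $W_n$ and $W_n'$. Let
\begin{equation*}
\Phi_N=\frac1N\sum_{\substack{2N<n\leqslant4N\\ n\text{ even}}}\phi_n .
\end{equation*}
A point of $W$ belongs to $W_n$ for at most $2^{R+1}$ values of $n$. Split each summand into the four blocks of Lemma~\ref{blocks} and apply \eqref{overlap}. On the preimage of any ball of radius $R$, the kernel of $\Phi_N$ has Schur norm at most
\begin{equation*}
1+2C_R\Big(\frac{2^{R+1}}N\Big)^{1/2}+C_R\frac{2^{R+1}(4N)^{2/3}}N ,
\end{equation*}
which tends to $1$ as $N\rightarrow\infty$.

For $0<t<1$ the kernel $t^{d(x,y)}$ is positive definite, since $d$ counts separating hyperplanes. By Theorem C(i), the function $\rho(g)=t^{|g|}1_{|g|\leqslant r}$ has $\|\rho\|_S\leqslant1+\varepsilon$ when $r$ is large. Given a finite subset of $\Gamma$ and $\varepsilon>0$, choose $t$ and then $r$ so that this holds and $|\rho-1|<\varepsilon$ on the subset. Next choose $R$ by Lemma~\ref{local}, and finally $N$ large. The function $\rho\Phi_N$ is finitely supported, is within $\varepsilon$ of $1$ on the subset, and has Schur norm at most $(1+\varepsilon)^3$.
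\end{proof}

As the kernel of $\Gamma\rightarrow G$ is amenable, there is a quotient morphism $q:C^*_r(\Gamma)\rightarrow C^*_r(G)$.

\begin{cor}\label{quotient}
The algebra $C^*_r(\Gamma)$ has {\rm CCAP}, while its quotient $C^*_r(G)$ fails {\rm OAP}. In particular $q$ has no completely bounded right inverse.
\end{cor}

\begin{proof}
Combine Theorem A with Propositions~\ref{noAP} and~\ref{WA}. A completely bounded right inverse of $q$ would transfer CBAP to $C^*_r(G)$.
\end{proof}

We come finally to reduced free products. For $0<t<1$ the formula
\begin{equation*}
\tau_t=(1-t)\tau_\Gamma+t\,\tau_G\circ q
\end{equation*}
defines a faithful trace on $C^*_r(\Gamma)$.

\begin{proposition}\label{main}
Let $0<t<1$, and let $B$ be a $C^*$-algebra with a faithful trace $\tau_B$ and a unitary of trace zero. Then the reduced free product $(C^*_r(\Gamma),\tau_t)\ast(B,\tau_B)$ does not have {\rm CBAP}. In particular, neither {\rm CCAP} nor {\rm CBAP} is preserved by reduced free products.
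\end{proposition}

\begin{proof}
Write $A=C^*_r(\Gamma)$. Let $(\mathcal A,\tau)$ be the free product, $E:\mathcal A\rightarrow A$ the trace preserving expectation, and $\|x\|_2=\tau(x^*x)^{1/2}$. Let $u\in B$ be a unitary of trace zero. Choose $g_1,g_2,\dots\in\Gamma$ with distinct nontrivial images in $G$. They are orthonormal for $\tau$ and have trace zero. Put $u_j=g_ju$.

In the free product Hilbert space, let $P$ be the projection onto the words which begin with a letter from $A$. The range of $P_j=u_jPu_j^*$ consists of words which begin with $g_j$, so the $P_j$ are mutually orthogonal. If $x\in A$ has trace zero, then $x=Px+(1-P)xP$. It follows that $\|\sum_{j\leqslant l}u_jxu_j^*\|\leqslant2\sqrt l\,\|x\|$. Taking $x=a^*a-\tau(a^*a)$, we get
\begin{equation}\label{powers}
\Big\|\frac1l\sum_{j\leqslant l}u_ja^*au_j^*\Big\|\leqslant\|a\|_2^2+2l^{-1/2}\|a\|^2,\qquad a\in A.
\end{equation}

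Suppose that $\mathcal A$ has CBAP with bound $c$. For a finite rank map $T$ on $\mathcal A$ with $\|T\|_{\rm cb}\leqslant c$, define
\begin{equation*}
S(a)=\frac1l\sum_{j\leqslant l}E\big(T(au_j^*)u_j\big),\qquad a\in A.
\end{equation*}
This is a finite rank map on $A$ with $\|S\|_{\rm cb}\leqslant c$. Since $\tau$ is a trace, $\|S(a)\|_2^2\leqslant l^{-1}\sum_j\|T(au_j^*)\|_2^2$. Applying $T$ to the column $(au_j^*)_j$ and using \eqref{powers}, we obtain
\begin{equation}\label{L2}
\|S(a)\|_2\leqslant c\big(\|a\|_2+2l^{-1/4}\|a\|\big).
\end{equation}
Extend $\tau_t$ normally to $A^{**}$. As $S$ has finite rank, Kaplansky's theorem shows that \eqref{L2} holds for $S^{**}$ on $A^{**}$. For contractions $y\in A^{**}$ and $a\in A$ this gives
\begin{equation*}
\|S^{**}(y)-y\|_2\leqslant(c+1)\|y-a\|_2+4cl^{-1/4}+\|S(a)-a\|.
\end{equation*}
Given finitely many $y$, we can make the right hand sides arbitrarily small by choosing first the elements $a$, then $l$, and then $T$. So there is a net of maps $S$ with $\|S^{**}(y)-y\|_2\rightarrow0$ for all $y\in A^{**}$.

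Let $\bar q:A^{**}\rightarrow LG$ be the normal extension of $q$. It identifies a central summand of $A^{**}$ with $LG$; let $\iota:LG\rightarrow A^{**}$ be the inverse identification. The maps $\bar qS^{**}\iota$ on $LG$ are normal, have finite rank and have cb norm at most $c$. Since $\tau_G\circ\bar q\leqslant t^{-1}\tau_t$, they converge to the identity pointwise in the $2$-norm of $\tau_G$, hence point-ultraweakly. Theorem A gives $\Lambda(G)\leqslant c$, contradicting Proposition~\ref{noAP}.

For the last assertion take $B=\C^2$ with equal weights and use Corollary~\ref{quotient}.
\end{proof}

\begin{remark}
{\rm (i) For $t=0$ and $B=\C^2$ the free product is $C^*_r(\Gamma\ast\mathbb Z/2)$, which has CCAP by Theorem B. Thus an arbitrarily small perturbation of one trace can turn a reduced free product with CCAP into one without CBAP.

(ii) The algebra $C^*_r(\Gamma)$ is not nuclear. The special case of nuclear factors, singled out in \cite{Eck}, is not decided by this example.}
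\end{remark}

\bigskip

\textbf{\small Acknowledgments.}
Besides the product formula of Boca and Bo\.zejko, the proof borrows several known devices. The telescoping functionals of Proposition~\ref{noAP} follow Enflo (\cite{Enf}) and, for groups, Lafforgue and de la Salle (\cite{LS}). Lemma~\ref{random} uses the deletion method of Erd\H{o}s, and building expanders into a presentation is an idea of Gromov. Truncating $t^{|g|}$ goes back to Haagerup, and combining it with a product of local multipliers is the strategy of \cite{RX} and \cite{Rec}. Sequences of $2$-cocycles tending to $1$ are used to obstruct liftings in \cite{ISW}. Inequality \eqref{powers} is the averaging argument of Powers and Avitzour (\cite{Avi}).

\end{document}
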